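\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\title[Limit shapes in every dimension]{Limit shapes for linear extensions\\ and partitions in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hook-length formulas determine the asymptotic number and the typical shape of standard Young tableaux and of plane partitions. No such formulas are known in higher dimensions. We prove that their asymptotic consequences nevertheless hold in every dimension. We give a variational formula and a unique limit shape for the linear extensions of $k$-dimensional diagrams and of mobile posets built on them. We show that solid and higher-dimensional partitions have a growth constant and a limit shape. We also show that random $k$-dimensional orders have a growth constant, and we find their limit shape explicitly: a random linear extension ranks the points by the sum of the Gaussian quantiles of their coordinates.
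\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hook-length formulas and asymptotics}
Computing the number $e(P)$ of linear extensions of a poset is $\#P$-complete \cite{BW}, and much of what is known about large posets comes from hook-length formulas. These give two kinds of asymptotic information: the growth rate of $e(P)$, and the \emph{limit shape} of a uniformly random linear extension.

For straight shapes, counted by Frame, Robinson and Thrall \cite{FRT}, limit shapes were found by Biane \cite{Bia} and by Pittel and Romik \cite{PR}. For skew shapes, Morales, Pak and Panova \cite{MPP} derived bounds from the Naruse formula \cite{Nar}. Morales, Pak and Tassy \cite{MPT} then proved that
\[
\log|\mathrm{SYT}(\lambda/\mu)|=\tfrac12\,n\log n+cn+o(n)
\]
when skew shapes of size $n$ converge suitably after scaling. Sun \cite{Sun} obtained a variational principle and a limit shape from the exactly solvable bead model.

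Park \cite{Park} proved a Naruse formula, and resulting bounds, for the \emph{mobile posets} of \cite{GMM}, in which $d$-complete posets hang from a border strip. That paper asks what happens when the border strip is replaced by a general skew shape. For three-dimensional diagrams no hook-length formula is known, even for a cube. The purpose of this paper is to obtain growth rates and limit shapes in all these cases without an exact formula.

\subsection{Diagrams and mobile posets in every dimension}
Fix $k\ge2$ and order $\R^k$ coordinatewise. We identify unit cells with their centers, the points of $\Lambda=(\mathbb Z+\frac12)^k$. A \emph{region} is a nonempty bounded open set $D\subset\R^k$ whose boundary has measure zero. Finite subposets $P_N\subset\Lambda$ \emph{approximate} $D$ if, for every compact $K\subset D$ and every open $G\supset\overline D$,
\[
\Lambda\cap NK\subset P_N\subset NG\qquad\text{for all large }N.
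\]

Below each cell $v\in P_N$ hang a finite poset $\p_v$ with $p_v\ge0$ elements. Call the resulting mobile poset $P_N(\p)$, and let $n$ be its size. Put $H(\p)=\prod_v p_v!/e(\p_v)$. When the hanging posets are $d$-complete, this is the product of their hook-lengths \cite{Pro}. We assume that the measures $N^{-k}\sum_vp_v\delta_{v/N}$ converge weakly to a measure on $D$ with bounded density $p$. The case $p_v=0$ is that of standard tableaux of $k$-dimensional shape.

Our first result uses a function $\sigma:[0,\infty)^k\to[-\infty,\infty)$ that depends only on $k$. It is constructed in Section~\ref{sec:entropy}.

\begin{theorem}\label{thm:main}
Among order-preserving functions $u:\R^k\to[0,1]$, the functional
\[
S(u)=\int_D\bigl(\sigma(\nabla u)+p\log u\bigr)
\]
attains a finite maximum, where $0\log0=0$. The maximizer $u^*$ is unique on $D$ up to a null set, and
\begin{equation}\label{eq:main}
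e(P_N(\p))=\frac{n!}{H(\p)\,N^{|P_N|}}\,\exp\bigl(N^kS(u^*)+o(N^k)\bigr).
\end{equation}
Let $f:P_N(\p)\to[n]$ be a uniformly random linear extension. For every $\eps>0$ there is $c>0$ such that, for large $N$,
\begin{equation}\label{eq:shape}
\Pr\Bigl(N^{-k}\sum_{v\in P_N}\bigl|f(v)/n-u^*(v/N)\bigr|>\eps\Bigr)\le e^{-cN^k}.
\end{equation}
\end{theorem}

\begin{corollary}
For every $k\ge2$, the ratio $e([N]^k)^{1/N^k}/N^{k-1}$ has a finite positive limit, and random standard tableaux of shape $[N]^k$ have a limit shape.
\end{corollary}

We know of no earlier proof of either assertion for any $k\ge3$.

\subsection{The $q$-analogue and higher-dimensional partitions}
A \emph{$k$-dimensional partition} of $n$ is an order-reversing array of nonnegative integers, indexed by $\mathbb N^k$, with sum $n$. Let $p_k(n)$ be their number. By the theory of $P$-partitions \cite[Section 3.15]{EC1}, they are governed by the major index $q$-analogue of $e([N]^k)$ with a natural labeling:
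\[
\sum_{n\ge0}p_k(n)q^n=\lim_{N\to\infty}\frac{e_q^{\mathrm{maj}}([N]^k)}{\prod_{i=1}^{N^k}(1-q^i)}.
\]
For $k=2$ the $q$-hook-length formula turns this into MacMahon's product. The asymptotics are then due to Wright \cite{Wri}, and the limit shape to Cerf and Kenyon \cite{CK} and to Okounkov and Reshetikhin \cite{OR}. For $k=1$ see \cite{Ver}. MacMahon's conjectured product for $k\ge3$ is false \cite{ABMM}, but the order of growth is known.

\begin{theorem}[Bhatia--Prasad--Arora \cite{BPA}]\label{thm:BPA}
For each fixed $k\ge1$ we have $\log p_k(n)=\Theta(n^{k/(k+1)})$.
\end{theorem}

The implied constants have been improved, see \cite{Yel}, and for solid partitions ($k=3$) the presumed limit has been estimated numerically \cite{MR,DG}. To our knowledge, neither the existence of this limit nor that of a limit shape has been proved for any $k\ge3$. Our second result gives both. The \emph{diagram} of a partition is the union of the unit cells of $[0,\infty)^{k+1}$ under its graph.

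\begin{theorem}\label{thm:solid}
For every $k\ge2$ there is a convex function $g:(0,\infty)^k\to[0,\infty)$, with integral $V\in(0,\infty)$, such that
\[
\lim_{n\to\infty}\frac{\log p_k(n)}{n^{k/(k+1)}}=(k+1)\,V^{1/(k+1)}.
\]
Let $\Omega\subset[0,\infty)^{k+1}$ be the set under the graph of $g$. Scale the diagram of a uniformly random $k$-dimensional partition of $n$ to have volume $V$. Then the volume of its symmetric difference with $\Omega$ tends to $0$ in probability.
\end{theorem}

\subsection{Random orders}
The \emph{random $k$-dimensional order} $\mathcal P_k(n)$ of Winkler \cite{Win} consists of $n$ independent uniform points of $(0,1)^k$. For $k=2$, its number of linear extensions is the size of the weak order interval below a random permutation.

\begin{theorem}[Brightwell \cite{Bri}]\label{thm:Bri}
With probability tending to $1$, the width of $\mathcal P_k(n)$ is at most $4kn^{1-1/k}$, and $e(\mathcal P_k(n))^{1/n}/n^{1-1/k}$ lies between $e^{-2}$ and $2k$.
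\end{theorem}

We show that this ratio converges. In this model the variational problem can be solved exactly in every dimension. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{thm:random}
For every $k\ge2$, the ratio $e(\mathcal P_k(n))^{1/n}/n^{1-1/k}$ converges in probability to a constant $c_k\in(0,\infty)$. If $f$ is a uniformly random linear extension of $\mathcal P_k(n)$, then in probability
\[
\frac1n\sum_{z\in\mathcal P_k(n)}\left|\frac{f(z)}n-\Phi\Bigl(\frac{\Phi^{-1}(z_1)+\dots+\Phi^{-1}(z_k)}{\sqrt k}\Bigr)\right|\longrightarrow0.
\]
\end{theorem}

The proofs follow the scheme of Cohn, Kenyon and Propp \cite{CKP}, in which a shape is cut into pieces of nearly constant slope. Sheffield \cite{She} developed this scheme for general random surfaces, and Lammers \cite{Lam} for stepped surfaces in all dimensions. For integer heights, our local estimates are variants of their results.

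In those works uniqueness comes from strict convexity of the surface tension. For linear extensions the slopes are unbounded and the limit shape can be discontinuous, even for Young diagrams \cite{BBFM}. A maximizer is thus not determined by its gradient. We instead use the FKG inequality to bound the fluctuations of every partial sum of heights by those of the total sum, which are known.

\subsection{Paper outline}
Section~\ref{sec:background} contains the background. In Section~\ref{sec:entropy} we define $\sigma$ and prove matching local estimates. Theorems~\ref{thm:main}, \ref{thm:random} and~\ref{thm:solid} are proved in Sections~\ref{sec:mobile}, \ref{sec:random} and~\ref{sec:solid}. Section~\ref{sec:final} has final remarks.

\section{Background and preliminaries}\label{sec:background}

We write $\|\cdot\|$ for the $\ell^1$ norm, $\one=(1,\dots,1)$, and $|\cdot|$ for cardinality or volume. The notation $a\ll b$ means $a_i<b_i$ for all $i$. The scale $N$ need not be an integer.

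\subsection{Order polytopes}
The order polytope $\mathcal O(P)$ of an $n$-element poset consists of the order-preserving maps $y:P\to[0,1]$. It is divided into $e(P)$ simplices of volume $1/n!$ \cite{Sta}. If $y$ is uniform in $\mathcal O(P)$, the ranks of its coordinates form a uniform linear extension $f$. The multiset of its coordinates is distributed as $n$ independent uniform variables. The Dvoretzky--Kiefer--Wolfowitz inequality therefore gives
\begin{equation}\label{eq:DKW}
\Pr\bigl(\max_v|f(v)/n-y_v|>t\bigr)\le2e^{-2nt^2}.
\end{equation}
Integrating out the hanging posets of a mobile gives
\begin{equation}\label{eq:integral}
\frac{e(P_N(\p))}{n!}=\frac1{H(\p)}\int_{\mathcal O(P_N)}\prod_vy_v^{p_v}\,dy.
\end{equation}

Let $\psi(s,R)=s+s\log(1+R/s)$, with $\psi(0,R)=0$. This function is continuous, nondecreasing in both variables, and homogeneous of degree one.

\begin{lemma}\label{lem:chains}
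Partition an $s$-element poset into chains, and assign an interval of length $R_i$ to the $i$th chain. Put $R=\sum R_i$. The order-preserving functions that map each chain into its interval have volume at most $e^{\psi(s,R)}$, and at most $e^{\psi(s,R)}$ of them are integer-valued.
\end{lemma}

\begin{proof}
If the chains have sizes $s_i$, both quantities are at most $\prod_i(R_i+s_i)^{s_i}/s_i!$. By the multinomial theorem this is at most $(R+s)^s/s!$, and $s!\ge(s/e)^s$.
\end{proof}

\subsection{A consequence of the FKG inequality}
The FKG inequality \cite{FKG,KR} says that two increasing, or two decreasing, functions are nonnegatively correlated under a log-supermodular distribution. It applies to the uniform measure on an order polytope. It also applies to finite order ideals $Y\subset\mathbb N^{k+1}$ with weight $q^{|Y|}$, $0<q<1$, by restricting to a box and passing to the limit. We use it in the spirit of Newman \cite{New}.

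\begin{lemma}\label{lem:FKG}
In either setting, let $F$ and $T-F$ be nonnegative increasing functions, with $\E T<\infty$. Then $\E e^{t(F-\E F)}\le\E e^{t(T-\E T)}$ for all real $t$.
\end{lemma}

\begin{proof}
By FKG and Jensen, $\E e^{tT}\ge\E e^{tF}\,\E e^{t(T-F)}\ge\E e^{tF}\,e^{t\E(T-F)}$.
\end{proof}

On $\mathcal O(P)$ take $T=\sum_vy_v$, which is distributed as a sum of $n$ independent uniform variables. Hoeffding's bound $\E e^{t(T-\E T)}\le e^{nt^2/8}$ shows that, for every $A\subset P$ and $F=\sum_{v\in A}y_v$,
\begin{equation}\label{eq:hoeffding}
\Pr(|F-\E F|>t)\le2e^{-2t^2/n}.
\end{equation}

\subsection{Order-preserving functions}
Let $\M_R$ be the set of order-preserving functions $\R^k\to[0,R]$, with the $L^1(D)$ pseudometric. Each $u\in\M_R$ is differentiable almost everywhere \cite{CC}, and $\nabla u$ is nonnegative and locally integrable.

Consider the cubes $b+[0,\theta]^k$ of a grid that meet a fixed bounded set. The oscillations $u(b+\theta\one)-u(b)$ telescope along diagonals, so their sum is $O(R\theta^{1-k})$. Hence $u$ lies between two step functions on this grid whose integrals differ by $O(R\theta)$. This gives the first two of the following facts.

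\begin{enumerate}
\item[(M1)] The space $\M_R$ is compact. (Pass to a subsequence that converges at all rational points.)
\item[(M2)] Let finite measures $\mu_N$ on a bounded set converge weakly to a measure $\mu$ with bounded density. For Lipschitz $F$, we have $\int F(u,w)\,d(\mu_N-\mu)\to0$ uniformly in $u,w\in\M_R$.
\item[(M3)] Let $K\subset D$ be compact and $\theta>0$ small. Every $w\in\M_R$ sufficiently close to $u$ satisfies $u(z-\theta\one)-\theta\le w(z)\le u(z+\theta\one)+\theta$ on $K$.
\end{enumerate}
For (M3), compare $w(z)$ with the averages of $w$ over $z\pm[0,\theta]^k$.

\subsection{Poisson points}
Let $\Pi$ be the Poisson process of intensity one on $\R^k$, and let $\Xi$ be $\Lambda$ or $\Pi$. When $\Xi=\Pi$ we take $P_N=\Pi\cap ND$. A statement holds \emph{eventually} if it holds for all large $N$ when $\Xi=\Lambda$, and with probability tending to $1$ when $\Xi=\Pi$. Limits involving $\Pi$ are in probability.

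The points of $\Xi$ in a cube of side $N$ can eventually be partitioned into $C_0N^{k-1}$ chains, where $C_0$ depends only on $k$. For $\Lambda$ use parallel lines. For $\Pi$ use Theorem~\ref{thm:Bri} and Dilworth's theorem.

For $v\in\Xi$, let $\rho_v$ be the minimum of $1$ and the $\ell^1$ distance from $v$ to $\Xi\setminus\{v\}$. For a bounded set $E$ with null boundary,
\begin{equation}\label{eq:rho}
N^{-k}\sum_{v\in\Xi\cap NE}|\log\rho_v|\longrightarrow C_1|E|
\end{equation}
in mean, with $C_1<\infty$. For $\Lambda$ we have $\rho_v=1$. For $\Pi$, a typical point has $\Pr(\rho_v<t)\le(2t)^k$, and the law of large numbers applies because $\rho_v$ has finite range of dependence.

\section{The entropy of a slope}\label{sec:entropy}

We treat three models together. In each, $\vol$ measures sets of order-preserving functions on a finite subset of $\Xi$.
\begin{itemize}
\item In the \emph{lattice model}, $\Xi=\Lambda$ and $\vol$ is Lebesgue measure.
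\item In the \emph{Poisson model}, $\Xi=\Pi$ and $\vol$ is Lebesgue measure.
\item In the \emph{integer model}, $\Xi=\Lambda$ and $\vol$ counts integer-valued functions.
\end{itemize}

\begin{definition}
For $a\in[0,\infty)^k$, $\delta>0$ and an integer $L\ge1$, let $T_L(a,\delta)$ be the set of order-preserving functions $x$ on $\Xi\cap[0,L]^k$ with $|x_v-a\cdot v|\le\delta L$ for all $v$. Put
\[
s_L(a,\delta)=L^{-k}\,\E\log\vol T_L(a,\delta),\qquad
\sigma(a)=\inf_{\delta>0}\ \limsup_{L\to\infty}s_L(a,\delta).
\]
\end{definition}

Each model has its own $\sigma$. Theorem~\ref{thm:main} uses that of the lattice model.

\begin{lemma}\label{lem:sigma}
In each model the following hold.
\begin{enumerate}
\item[(i)] $L^{-k}\log\vol T_L(a,\delta)-s_L(a,\delta)\to0$ as $L\to\infty$.
\item[(ii)] $\sigma$ is upper semicontinuous, and $\sigma(a)\le C(1+\|a\|)$ for a constant $C$.
\item[(iii)] $\sigma(a)>-\infty$ if $a\gg0$. In the integer model $\sigma\ge0$ everywhere.
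\item[(iv)] In the lattice and Poisson models, $\sigma(ta)=\sigma(a)+\log t$ for $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Only the Poisson model needs proof. Add a point $v$ to a set of $s$ points. The new polytope projects onto the old one, because the bounds $a\cdot z\pm\delta L$ are order-preserving in $z$. The length of a fiber is a concave function bounded by $2\delta L$. It equals $2\delta L$ when the points above $v$ take their upper bounds and the others take their lower bounds. By comparison with a cone, its mean is at least $2\delta L/(s+1)$.

Adding a point thus changes $\log\vol T_L$ by at most $|\log2\delta L|+\log(s+1)$. The Poincar\'e inequality $\operatorname{Var}F(\Pi)\le\E\int(F(\Pi\cup\{z\})-F(\Pi))^2dz$ \cite[Chapter 18]{LP} bounds the variance by $O(L^k\log^2L)$.

(ii) If $\|a'-a\|\le\delta$, then $T_L(a',\delta)\subset T_L(a,2\delta)$. This gives semicontinuity. Lemma~\ref{lem:chains} and (i) give $\sigma(a)\le\psi(2,C_0(\|a\|+2))$.

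(iii) For large $L$, the set $T_L$ contains the function $\lfloor a\cdot v\rfloor$. It also contains the box $|x_v-a\cdot v|\le\frac12\rho_v\min_ia_i$, whose volume is controlled by \eqref{eq:rho}.

(iv) We have $T_L(ta,t\delta)=tT_L(a,\delta)$.
\end{proof}

For $u\in\M_R$ put $I(u)=\int_D\sigma(\nabla u)\in[-\infty,\infty)$. For an order-preserving $x:P_N\to[0,RN]$, define $\hat x\in\M_R$ by
\[
\hat x(z)=N^{-1}\max\{x_v:v\in P_N,\ v\le Nz\},\qquad\max\varnothing=0.
\]
Then $\hat x(v/N)=x_v/N$. Let $u_r$ be the convolution of $u$ with a standard even mollifier of radius $r$. The two local estimates are as follows.

\begin{proposition}\label{prop:upper}
If $u\in\M_R$ and $M>I(u)$, then $u$ has a neighborhood $U$ such that eventually $\vol\{x:\hat x\in U\}\le e^{MN^k}$.
\end{proposition}

\begin{proposition}\label{prop:lower}
Let $u\in\M_R$ and $M<I(u)$, and let $\ell$ be an affine function with $\nabla\ell\gg0$. For every sufficiently small $r$ there is a constant $K$ such that, with $w=u_r+\ell$, eventually
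\[
\vol\{x:\ |x_v-Nw(v/N)|\le K\text{ for all }v\in P_N\}\ge e^{MN^k}.
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:upper}}
Let $h=\max(\sigma(\nabla u),-A)+1/A$, with $A$ so large that $\int_Dh<M$. Almost every $z\in D$ is both a Lebesgue point of $h$ and a point of differentiability of $u$. For such $z$ put $a=\nabla u(z)$, and choose $\delta$ with $\limsup_Ls_L(a,\delta)<h(z)$. Every sufficiently small closed cube $Q$ with center $z$ and side $\lambda$ has these two properties:
\begin{itemize}
\item the concentric cube of side $2\lambda$ lies in $D$, and on it $u$ is within $\delta\lambda/4$ of its tangent affine function at $z$;
\item $|Q|\limsup_Ls_L(a,\delta)<\int_Qh$.
\end{itemize}

Choose $C$ so that $P_N$ is eventually a union of $CN^{k-1}$ chains. For small $\beta>0$, Vitali's covering theorem gives finitely many disjoint cubes $Q_j$ of this kind, with data $a_j,\delta_j,\lambda_j$, such that
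\begin{equation}\label{eq:vitali}
\Bigl|D\setminus\bigcup_jQ_j\Bigr|<\beta,\qquad\sum_j\int_{Q_j}h+\psi(2\beta,CR)<M.
\end{equation}
By (M3), there is a neighborhood $U$ of $u$ whose members are within $\delta_j\lambda_j/2$ of the $j$th tangent function on $Q_j$, for every $j$.

Inside $NQ_j$ take a cube with integer vertices and side $L_j=N\lambda_j+O(1)$. Suppose $\hat x\in U$ and $N$ is large. After a translation and the subtraction of an integer, both independent of $x$, the restriction of $x$ to this cube belongs to $T_{L_j}(a_j,\delta_j)$. By Lemma~\ref{lem:sigma}(i), these restrictions eventually have volume at most $\exp(N^k\int_{Q_j}h)$.

At most $2\beta N^k$ points of $P_N$ lie outside the cubes, eventually. By Lemma~\ref{lem:chains}, the restrictions to those points have volume at most $\exp(N^k\psi(2\beta,CR))$. Multiply these bounds and use \eqref{eq:vitali}. \qed

\subsection{Proof of Proposition~\ref{prop:lower}}
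We choose slopes on small cubes, glue functions with these slopes by a cutoff, and compute the volume obtained.

\smallskip\noindent\emph{Choice of slopes.}
For $b\gg0$ put $\sigma_*(b)=\sup\{\sigma(a):0\le a\ll b\}$. This function is finite, order-preserving and lower semicontinuous. We have $\partial_iu_r\ge(\partial_iu)_r$, and the right side tends to $\partial_iu$ almost everywhere. So at almost every point, $\nabla u\ll\nabla u_r+\nabla\ell$ for small $r$. Since $\sigma_*(\nabla u_r+\nabla\ell)\ge\sigma_*(\nabla\ell)$, Fatou's lemma gives
\[
\int_D\sigma_*(\nabla w)>M
\]
for all small $r$. Fix such an $r$, and fix $\eps_0\in(0,1)$ with $\nabla\ell\ge2\eps_0\one$. Put $C_2=C_1+|\log2\eps_0|$.

Let $B$ range over the closed cubes of a fine grid that are contained in $D$. Let $b_B$ be the coordinatewise minimum of $\nabla w$ on $B$. Apply Fatou's lemma to $\sum|B|\sigma_*(b_B)$ as the mesh tends to zero. We find a grid and slopes $0\le a_B\ll b_B$ such that
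\begin{equation}\label{eq:slopes}
\sum_B|B|\,\sigma(a_B)-C_2\Bigl|D\setminus\bigcup B\Bigr|>M.
\end{equation}
Choose $0<\eps\le\eps_0$ with $a_B+\eps\one\le b_B$ for all $B$. Let $\eta>0$ be small and $\delta=\eta\eps$. For each $B$ fix an integer $L_B\ge1/\eta$ with $s_{L_B}(a_B,\delta)\ge\sigma(a_B)-\eta$. None of these choices depends on $N$.

\smallskip\noindent\emph{Gluing.}
Pack $NB$, except for a margin of bounded width, with cubes $Q$ that have integer vertices and side $L=L_B$. On each $Q$ choose any function $x^Q$ from the translated copy of $T_L(a_B,\delta)$. If $Q$ has lowest vertex $c$, put
\[
\varphi_v=x^Q_v-a_B\cdot(v-c),\qquad
\chi(v)=\min\Bigl(1,\frac{\operatorname{dist}(v,\partial Q)}{\eta L}\Bigr),\qquad
y_v=\chi(v)\varphi_v.
\]
At each \emph{leftover} point $v\in P_N$, lying in no $Q$, choose any $y_v$ with $|y_v|\le\eps_0\rho_v$. Set $W(v)=Nw(v/N)$ and $x_v=W(v)+y_v$. The $y_v$ are bounded independently of $N$. We claim that $x$ is order-preserving.

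Let $v<v'$. If both points lie in the same cube $Q$, then
\begin{align*}
y_{v'}-y_v&=\chi(v')(\varphi_{v'}-\varphi_v)+(\chi(v')-\chi(v))\varphi_v\\
&\ge-a_B\cdot(v'-v)-(\delta/\eta)\|v'-v\|\\
&=-(a_B+\eps\one)\cdot(v'-v)\ \ge\ W(v)-W(v').
\end{align*}
Otherwise $|y_v|\le\eps_0\|v'-v\|$. This is clear for a leftover point, and for $v\in Q$ it follows from $|y_v|\le\eps\operatorname{dist}(v,\partial Q)$. The same bound holds for $y_{v'}$, while $W(v')-W(v)\ge2\eps_0\|v'-v\|$. The claim follows.

\smallskip\noindent\emph{Volume in the lattice and Poisson models.}
The map from our choices to $x$ is affine and diagonal, with Jacobian $\prod\chi(v)$. For each cube,
\[
\E\sum_{v\in\Xi\cap Q}|\log\chi(v)|\le2kL^{k-1}\int_0^{\eta L}\log\frac{\eta L}{t}\,dt=2k\eta L^k.
\]
For $\Lambda$, this uses that midpoint sums underestimate the integral of a convex function. The configurations of points in the cubes $Q\subset NB$ are independent and identically distributed. The law of large numbers and \eqref{eq:rho} show that the logarithm of the volume obtained, divided by $N^k$, is at least
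\[
\sum_B|B|\bigl(\sigma(a_B)-\eta-2k\eta\bigr)-C_2\Bigl|D\setminus\bigcup B\Bigr|-o(1).
\]
By \eqref{eq:slopes}, this exceeds $M$ for small $\eta$.

\smallskip\noindent\emph{Volume in the integer model.}
Take $y_v=0$ at the leftover points, and replace $x$ by $\lfloor x\rfloor$, which is still order-preserving. Since $x^Q$ is integer-valued, $\lfloor x\rfloor$ determines $x^Q_v$ wherever $\chi(v)=1$. There are at most $3k\eta L^k$ other points in $Q$. By Lemma~\ref{lem:chains}, there are at most $\exp(L^k\psi(3k\eta,\|a_B\|+2))$ possibilities for $x^Q$ on them. The preceding estimate therefore holds with $2k\eta$ replaced by $\psi(3k\eta,\|a_B\|+2)$, which also tends to zero with $\eta$. \qed

\section{Linear extensions of mobile posets}\label{sec:mobile}

We work in the lattice model, or in the Poisson model with all $p_v=0$. For $U\subset\M_1$ put
\[
Z_N(U)=\int_{\hat x\in U}\prod_v(x_v/N)^{p_v}\,dx,
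\]
where $x:P_N\to[0,N]$ is order-preserving. The substitution $x=Ny$ in \eqref{eq:integral} gives
\begin{equation}\label{eq:eZ}
e(P_N(\p))=\frac{n!}{H(\p)N^{|P_N|}}\,Z_N(\M_1).
\end{equation}
If $y$ is uniform in $\mathcal O(P_N(\p))$, then $\Pr(\hat x\in U)=Z_N(U)/Z_N(\M_1)$. In the Poisson model such probabilities are conditional on $\Pi$.

\begin{lemma}\label{lem:weighted}
Let $u\in\M_1$.
\begin{enumerate}
\item[(a)] If $M>S(u)$, some neighborhood $U$ of $u$ has $Z_N(U)\le e^{MN^k}$ eventually.
\item[(b)] If $M<S(u)$, every neighborhood $U$ of $u$ has $Z_N(U)\ge e^{MN^k}$ eventually.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $\theta>0$ with $I(u)+\int_Dp\log(u+\theta)<M$. By (M2),
\[
N^{-k}\sum_vp_v\log(x_v/N)\le\int_Dp\log(\hat x+\theta)+o(1)
\]
uniformly in $x$. The integral on the right is continuous in $\hat x$. Now apply Proposition~\ref{prop:upper}.

(b) Take an affine $\ell$ with $\nabla\ell\gg0$ and $\frac13\le\ell\le\frac23$ near $\overline D$. By Lemma~\ref{lem:sigma}(iv), $S((1-t)u)>M$ for small $t>0$. Apply Proposition~\ref{prop:lower} to $(1-t)u$ and $t\ell$, so that $w=(1-t)u_r+t\ell$.

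Near $\overline D$, the function $w$ is bounded away from $0$ and $1$. Hence the functions $x$ obtained take values in $[0,N]$ for large $N$. By (M2) they satisfy $\hat x\to w$ in $L^1(D)$, so $\hat x\in U$ if $t$ and $r$ are small. Their weights are $\exp(N^k\int_Dp\log w+o(N^k))$. Finally, $\lim_{r\to0}\int_Dp\log w\ge\int_Dp\log((1-t)u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $U$ is an open neighborhood as in Lemma~\ref{lem:weighted}(a), then part (b) shows that $S\le M$ on $U$. So $S$ is upper semicontinuous on the compact space $\M_1$, and it attains a maximum $S^*$. This maximum is finite, as is seen by taking a function equal to $\ell$ on $D$. Covering $\M_1$ by finitely many neighborhoods gives
\[
N^{-k}\log Z_N(\M_1)\longrightarrow S^*.
\]
Together with \eqref{eq:eZ}, this proves \eqref{eq:main}. It also shows, by part (b), that every neighborhood of every maximizer has probability $e^{-o(N^k)}$.

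Suppose two maximizers $u,u'$ differ on a subset of $D$ of positive measure. Then there are a cube $B\subset D$ and an $\eps>0$ with $|\int_Bu-\int_Bu'|>4\eps$. Let $F=\sum_{v\in P_N\cap NB}y_v$. By (M2), $N^{-k}F-\int_B\hat x\to0$ uniformly in $x$. Hence both of the events
\[
\Bigl|N^{-k}F-\int_Bu\Bigr|<\eps,\qquad\Bigl|N^{-k}F-\int_Bu'\Bigr|<\eps
\]
have probability $e^{-o(N^k)}$. On at least one of them $|F-\E F|>\eps N^k$. Since $n=\Theta(N^k)$, this contradicts \eqref{eq:hoeffding} for the poset $P_N(\p)$. So there is a unique maximizer $u^*$.

The complement of an open ball about $u^*$ is compact, and $S<S^*$ on it. By Lemma~\ref{lem:weighted}(a), it eventually has probability at most $e^{-cN^k}$ for some $c>0$. Now (M2) and \eqref{eq:DKW} give \eqref{eq:shape}.
\end{proof}

The same proof establishes Theorem~\ref{thm:main} in the Poisson model. There the error in \eqref{eq:main} is $o(N^k)$ in probability, and \eqref{eq:shape} holds eventually.

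\section{Application: random $k$-dimensional orders}\label{sec:random}

In this section $\sigma$ belongs to the Poisson model. Symmetry determines it up to an additive constant.

\begin{lemma}\label{lem:poisson}
We have $\sigma(a)=\sigma(\one)+\frac1k\sum_i\log a_i$.
\end{lemma}

\begin{proof}
Let $A$ be a positive diagonal matrix of determinant one, and let $0\le a\ll b$. Apply Proposition~\ref{prop:lower} with $D=A(0,1)^k$, with $u$ affine of slope $a$ near $\overline D$, and with $\nabla\ell=b-a$. For every $M<\sigma(a)$, the order-preserving functions on $\Pi\cap ND$ within a bounded distance of $b\cdot v$ eventually have volume at least $e^{MN^k}$.

The map $A^{-1}$ preserves both the order and the law of $\Pi$. For any $\delta>0$ and large integers $N$, it carries these functions into $T_N(Ab,\delta)$. By Lemma~\ref{lem:sigma}(i), $\sigma(Ab)\ge\sigma(a)$.

If $a\gg0$, take $b=ta$ and let $t\downarrow1$. Lemma~\ref{lem:sigma}(iv) gives $\sigma(Aa)\ge\sigma(a)$, and using $A^{-1}$ gives equality. With Lemma~\ref{lem:sigma}(iv), this proves the formula for $a\gg0$. If some $a_i=0$, then $\sigma(a)\le\inf_{b\gg a}\sigma(b)=-\infty$.
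\end{proof}

We solve the resulting variational problem by rotating Gaussian coordinates, an idea used by Rioul \cite{Rio} for the entropy power inequality.

\begin{lemma}\label{lem:gauss}
Every order-preserving $u:(0,1)^k\to[0,1]$ satisfies
\[
\frac1k\sum_{i=1}^k\int_{(0,1)^k}\log\partial_iu\le-\frac12\log k.
\]
Equality holds for $u(z)=\Phi\bigl(k^{-1/2}\sum_i\Phi^{-1}(z_i)\bigr)$.
\end{lemma}

\begin{proof}
Let $\xi$ be a standard Gaussian vector in $\R^k$, and put
\[
\phi=\Phi',\qquad s=k^{-1/2}\sum_i\xi_i,\qquad U(\xi)=u(\Phi(\xi_1),\dots,\Phi(\xi_k)).
\]
Almost everywhere $\partial_iU=\phi(\xi_i)\partial_iu$, and the derivative of $U$ in the unit direction $\one/\sqrt k$ is $U'=k^{-1/2}\sum_i\partial_iU$. By the AM--GM inequality, $\frac1k\sum_i\log\partial_iU\le\log(U'/\sqrt k)$. Since $s$ and each $\xi_i$ have the same distribution,
\[
\frac1k\sum_i\int\log\partial_iu+\frac12\log k\ \le\ \E\log\frac{U'}{\phi(s)}\ \le\ \log\E\frac{U'}{\phi(s)}.
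\]
Condition on the component of $\xi$ orthogonal to $\one$, which is independent of $s$. The last expectation becomes the integral of $U'$ along a line. This is at most $1$, because $U$ is nondecreasing on the line and takes values in $[0,1]$. All the inequalities are equalities for $U=\Phi(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $D=(0,1)^k$ and $N=n^{1/k}$. By Lemmas~\ref{lem:poisson} and~\ref{lem:gauss}, the unique maximizer is the function in Lemma~\ref{lem:gauss}, and $S^*=\sigma(\one)-\frac12\log k$.

We may realize $\mathcal P_k(n)$ and $N^{-1}P_N$ as the first $n$ and the first $m$ terms of one sequence of independent uniform points, where $m$ is Poisson with mean $n$. With probability tending to $1$ we have $|m-n|\le n^{2/3}$. Restriction from the larger poset to the smaller one is surjective on linear extensions. Its fibers have size at most $(2n)^{n^{2/3}}=e^{o(n)}$, and it changes each label by at most $n^{2/3}$.

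The exponential estimates \eqref{eq:main} and \eqref{eq:shape} therefore pass from $P_N$ to $\mathcal P_k(n)$. Stirling's formula gives $c_k=e^{\sigma(\one)-1}/\sqrt k$.
\end{proof}

\section{Higher-dimensional partitions}\label{sec:solid}

In this section $\sigma$ belongs to the integer model. Partitions are order-reversing, so we use Sections~\ref{sec:background} and~\ref{sec:entropy} after the reflection $z\mapsto-z$. For an order-reversing $u$ with values in $[0,R]$, and for $z\gg0$, put
\[
J_R(u)=\int_{(0,R)^k}\bigl(\sigma(-\nabla u)-ku\bigr),\qquad
g(z)=\sup_{a\ge0}\bigl(\sigma(a)-a\cdot z\bigr).
\]
This is the Wulff construction, which Shlosman \cite{Shl} described for ordinary and plane partitions. The function $g$ is nonnegative, convex and order-reversing. Let $V=\int g$, and let $\Omega$ be the set under its graph.

We need two lemmas. The first solves the variational problem. The second shows that the long arms of a diagram carry little entropy.

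\begin{lemma}\label{lem:wulff}
We have $V<\infty$ and $J_R(u)\le V$ for all $R$ and $u$. Moreover, $J_R(\min(g,R))\to V$ as $R\to\infty$.
\end{lemma}

\begin{proof}
On a line in direction $i$, an element of $T_L(a,\delta)$ is encoded by $L$ nonnegative integer increments with sum at most $(a_i+2\delta)L$. For any $t>0$ there are at most $e^{t(a_i+2\delta)L}(1-e^{-t})^{-L}$ such sequences. Hence
\[
\sigma(a)\le ta_i-\log(1-e^{-t}).
\]
Taking $t=z_i$ gives $g(z)\le-\log(1-e^{-\max_iz_i})$. So $V<\infty$, and $g(z)\to0$ as any coordinate of $z$ tends to infinity.

For $u$ as above, $\int_0^Rz_i(-\partial_iu)\,dz_i\le\int_0^Ru\,dz_i$. Integrating the inequality $\sigma(-\nabla u)\le g-z\cdot\nabla u$ thus gives $J_R(u)\le V$.

Taking $t=z_i/2$ shows that $\sigma(a)-a\cdot z\to-\infty$ as $\|a\|\to\infty$. By upper semicontinuity, the supremum defining $g(z)$ is attained. Where $g$ is differentiable, the maximizing $a$ must be $-\nabla g(z)$. Hence $\sigma(-\nabla g)=g-z\cdot\nabla g$ almost everywhere.

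Since $g$ is convex, it is locally Lipschitz, and $\int z_i(-\partial_ig)=V$ by Tonelli's theorem. Therefore $\int\sigma(-\nabla g)=(k+1)V$. As $\sigma\ge0$, monotone convergence gives
\[
J_R(\min(g,R))\ge\int_{(0,R)^k\cap\{g<R\}}\sigma(-\nabla g)-kV\longrightarrow V.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:arms}
Fix $A,\eps>0$. If $R$ is large enough, then for all large $N$ the map $Y\mapsto Y\cap[0,\lfloor RN\rfloor]^{k+1}$ is at most $e^{\eps N^k}$-to-one on diagrams with $|Y|\le AN^{k+1}$.
\end{lemma}

\begin{proof}
First, an order ideal of $\mathbb N^k$ with at most $s$ cells, $s\ge1$, can be partitioned into $O(s^{1-1/k})$ chains. Indeed, let $m=\lceil s^{1/k}\rceil$. The cells in $[m]^k$ lie on $m^{k-1}$ lines. Every other cell lies on an axis-parallel line containing more than $m$ cells of the ideal, and there are at most $ks/m$ such lines.

Fix one of the $k+1$ coordinate directions, and let $Y_1\supset Y_2\supset\cdots$ be the slices of $Y$ across it. They are order ideals of $\mathbb N^k$, with $|Y_T|\le s_T:=AN^{k+1}/T$. Put $T_0=\lfloor RN\rfloor$. By Theorem~\ref{thm:BPA} in dimension $k-1$, there are $e^{o(N^k)}$ possibilities for $Y_{T_0}$.

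Given $Y_T$, the slices $Y_{T+1},\dots,Y_{2T}$ are encoded by an order-reversing function $Y_T\to\{0,\dots,T\}$. Write $T=\tau N$. By Lemma~\ref{lem:chains}, the logarithm of the number of such functions is at most
\[
\psi\bigl(s_T,\,O(Ts_T^{1-1/k})\bigr)=\frac{AN^k}{\tau}\Bigl(1+\log\bigl(1+O(\tau^{1+1/k})\bigr)\Bigr).
\]
The sum over $T=2^jT_0$, $j\ge0$, is $O(N^kR^{-1}\log R)$. Finally, $Y$ is determined by its truncation together with these slices in all $k+1$ directions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solid}]
Give each diagram $Y$ the weight $e^{-k|Y|/N}$. Let $G_N$ be the total weight, and let $\Pr_N$ be the associated probability measure. We first study this measure and then condition on $|Y|$.

\smallskip\noindent\emph{The generating function.}
By Theorem~\ref{thm:BPA}, there is $A$ such that the diagrams with $|Y|>AN^{k+1}$ have total weight at most $1$ for large $N$. Fix $\eps>0$ and take $R$ from Lemma~\ref{lem:arms}.

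A diagram inside $[0,RN]^{k+1}$ is an integer-valued order-reversing function $x$ on $\Lambda\cap(0,RN)^k$. By (M2), its weight is $\exp(-kN^k\int_{(0,R)^k}\hat x+o(N^k))$. By Proposition~\ref{prop:upper}, compactness and Lemma~\ref{lem:wulff}, these diagrams have total weight at most $e^{(V+\eps)N^k}$. Truncation does not decrease the weight, so $G_N\le1+e^{(V+2\eps)N^k}$.

Conversely, apply Proposition~\ref{prop:lower} on $(0,R)^k$ to $u=\min(g,R)$, extended by the value $R$ outside the open orthant. Take $R$ large, and take $\ell$ small and positive on the closed cube. The functions obtained are positive for large $N$, so they are partitions. By Lemma~\ref{lem:wulff}, for any $\eps,\eps'>0$ and large $N$, the diagrams with $|(Y/N)\triangle\Omega|<\eps$ have total weight at least $e^{(V-\eps')N^k}$.

It follows that, for every $\eps>0$,
\begin{equation}\label{eq:grand}
N^{-k}\log G_N\to V,\qquad{\Pr}_N\bigl(|(Y/N)\triangle\Omega|<\eps\bigr)\ge e^{-o(N^k)}.
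\end{equation}
The lower bound in Theorem~\ref{thm:BPA} shows that $V>0$.

\smallskip\noindent\emph{Concentration.}
Put $X=|Y/N|$ and $X'=|(Y/N)\cap\Omega|$. For $|t|<1$ we have $\E e^{tkN^kX}=G_{N/(1-t)}/G_N$, so
\[
N^{-k}\log\E e^{tkN^kX}\longrightarrow V\bigl((1-t)^{-k}-1\bigr).
\]
These functions are convex in $t$, so their derivatives at $0$ converge. This gives $\E X\to V$, and then
\[
\lim_{N\to\infty}N^{-k}\log\E e^{tkN^k(X-\E X)}=V\bigl((1-t)^{-k}-1-kt\bigr)=O(t^2).
\]
Both $X'$ and $X-X'$ are increasing functions of $Y$. By Lemma~\ref{lem:FKG}, the same upper bound holds with $X'$ in place of $X$. Markov's inequality, with small $t$ of either sign, shows that $X$ and $X'$ deviate from their means by a fixed amount with probability at most $e^{-cN^k}$.

Comparing this with \eqref{eq:grand} forces $\E X'\to V$. Since $|(Y/N)\triangle\Omega|=X+V-2X'$, for each $\eps>0$ there is $c>0$ such that, for large $N$,
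\begin{equation}\label{eq:conc}
{\Pr}_N\bigl(|(Y/N)\triangle\Omega|>\eps\bigr)\le e^{-cN^k}.
\end{equation}

\smallskip\noindent\emph{Fixed size.}
Define $N$ by $n=VN^{k+1}$. From $p_k(n)\le G_Ne^{kn/N}$ we get $\log p_k(n)\le(k+1)VN^k+o(N^k)$.

For the lower bound put $N'=(1-\eps)N$. By \eqref{eq:conc}, at least half of $G_{N'}$ comes from diagrams with $(1-2\eps)^{k+1}n\le|Y|\le n$. The sequence $p_k$ is nondecreasing, since one may add a cell along a fixed axis. Hence
\[
n\,p_k(n)\exp\bigl(-k(1-2\eps)^{k+1}n/N'\bigr)\ge\tfrac12G_{N'}.
\]
Letting $n\to\infty$ and then $\eps\to0$ gives $\log p_k(n)\sim(k+1)VN^k$. This is the first assertion.

In particular $\Pr_N(|Y|=n)=e^{-o(N^k)}$. Conditioned on this event, $Y$ is uniform among diagrams of size $n$, so \eqref{eq:conc} gives the second assertion.
\end{proof}

\section{Final remarks}\label{sec:final}

\subsection{Mobiles of general skew shapes}
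For $k=2$, formula \eqref{eq:main} determines the number of linear extensions of the mobiles in Park's question \cite{Park} up to a factor $e^{o(n)}$, when the skew shapes approximate a region and the hanging sizes have a limiting density. It is not an exact Naruse formula. Apart from the factor $n!/H(\p)$, the hanging posets affect the growth rate and the limit shape only through their density $p$.

\subsection{The constants}
We do not evaluate $\sigma$ in the lattice or integer model for $k\ge3$, nor any of the constants $c_k$. For solid partitions, the simulations in \cite{DG} suggest that the limit in Theorem~\ref{thm:solid} is about $1.822$, whereas MacMahon's product would give about $1.79$. Our results do not decide whether these constants differ.

\subsection{Sampling}
Wang \cite{Wang} recently showed that a nearly uniform linear extension of any $n$-element poset can be generated in $O(n^2\log n)$ operations. This gives a way to explore the limit shapes of Theorem~\ref{thm:main} numerically. It would be interesting to know whether the limit shape of $[N]^3$ is continuous in the open cube, as that of the random order is.

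\end{document}
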